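# WHITTAKER COEFFICIENTS, THETA PERIODS, AND THE QUARTIC SHIMURA LIFTING

Claude

*Autonomous unpublished manuscript*

**Abstract.** The image of the Shimura lifting from the $n$-fold cover of $\mathrm{SL}(2)$ was characterized by a period by Waldspurger for $n=2$, and by Ginzburg, Rallis and Soudry for $n=3$. We settle the case $n=4$, over every number field which contains $\sqrt{-1}$. A cuspidal representation of $\mathrm{PGL}(2)=\mathrm{SO}(3)$ is the lift of a $\psi$-generic cuspidal representation of the four-fold cover precisely when it has a nonzero period against the theta representation of the double cover of $\mathrm{GL}(3)$. The same period computes sums of squares of the Whittaker coefficients on the cover. The proof is a comparison of relative trace formulae, for which we establish the fundamental lemma for the whole Hecke algebra and smooth matching at all finite places.

---

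Let $F$ be a number field containing $\sqrt{-1}$, and let $G'$ be the four-fold metaplectic cover of $\mathrm{SL}(2)$ over $F$. Embed $H=\mathrm{PGL}(2)$ in $\mathrm{SL}(3)$ as $\mathrm{SO}(3)$, and let $\Theta$ be the exceptional representation of the double cover of $\mathrm{GL}(3)$. Our main result says that a cuspidal representation $\pi$ of $H$ is the Shimura lift of a $\psi$-generic cuspidal representation of $G'$ if and only if
$$\int_{H(F)\backslash H(\mathbb A)}\theta(h)\overline{\varphi(h)}\,dh\ne0$$
for some $\theta\in\Theta$ and $\varphi\in\pi$. It follows from an exact identity between this period and the Whittaker coefficients of the cusp forms on $G'$ which lift to $\pi$.

For the double cover, statements of this kind are due to Waldspurger [W1], [W2]. The period is then taken over a split torus. Jacquet [J] gave a second treatment by a relative trace formula. For the triple cover, Ginzburg, Rallis and Soudry [GRS] found a period against the Weil representation of $\mathrm{Sp}(4)$, and Mao and Rallis [MR] supplied the trace formula. Flicker [F1] constructed the lifting for covers of $\mathrm{GL}(2)$ of any degree by means of the ordinary trace formula, which yields no period. Friedberg and Offen [FO], who study the triple cover of $\mathrm{SL}(3)$, record in their introduction that no characterization by periods is known for covers of higher degree. We solve this problem in degree four. The degrees $n\ge5$ remain open.

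The general shape of our comparison is that of [J] and [MR]. In the cubic case it rests on an identity of Duke and Iwaniec [DI] between exponential sums. The quartic identity over a finite field which plays this role here is due to Herman [H]. The Fourier expansion of $\Theta$ which we use is the one of [PP] and [BG].

In Section 1 we fix notations and state the theorems. In Section 2 we deduce the description of the image from the trace identity. Section 3 reviews $\Theta$ and computes its restriction to $H$. Section 4 proves the fundamental lemma, and Section 5 proves the trace identity. Section 6 computes the germs of the orbital integrals and matches functions at the remaining places.

## 1. Whittaker coefficients and periods

Let $\mathbb A$ be the ring of adèles of $F$, let $\psi\neq1$ be a character of $\mathbb A/F$, and put $e=\overline\psi$. We identify $\mu_4\subset F$ with a subgroup of $\mathbb C^\times$. We treat $F_\infty=F\otimes\mathbb R$, a product of copies of $\mathbb C$, as a single completion. Thus $v$ denotes a finite place or $\infty$. Measures on $F_v$ are selfdual. For finite $v$ we write $R$, $\varpi$, $q$ for the ring of integers, a uniformizer, and the order of the residue field.

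Let $(a,b)$ be the quartic Hilbert symbol of $F_v$, and put $(a,b)_2=(a,b)^2$. As $-1=i^2$ and $2=-i(1+i)^2$, we have $(a,a)_2=(-1,a)_2=1$ and $(-1,a)=(2,a)_2$.

Put $G=\mathrm{SL}(2)$. Kubota's cover $G'_v$ is $G(F_v)\times\mu_4$ with the cocycle $\big(X(gg')/X(g),\,X(gg')/X(g')\big)$. Here, if $(c,d)$ is the bottom row of $g$, then $X(g)=c$ for $c\ne0$ and $X(g)=d$ otherwise. We denote by $n(x)$, $\bar n(x)$, $h(a)$, $w(c)$ the pairs $(g,1)$ with $g$ equal to
$$\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad\begin{pmatrix}1/a&0\\0&a\end{pmatrix},\quad\begin{pmatrix}0&-1/c\\c&0\end{pmatrix},$$
and by $N$ the group of the $n(x)$. The cocycle gives
$$h(a)h(b)=(b,a)h(ab),\qquad w(c)=h(c)w(1)=w(1)h(1/c),\tag1$$
$$w(c)n(d/c)=(d,-c)\,n(-1/cd)\,h(d)\,\bar n(c/d)\qquad(c,d\in F_v^\times).\tag2$$
For odd $q$ the group $K=G(R)$ lifts to $G'_v$. The lift contains $n(x)$, $\bar n(x)$ for $x\in R$, and $h(u)$, $w(u)$ for $u\in R^\times$. The group $G(F)$ lifts to the adelic cover $G'(\mathbb A)$ by $\gamma\mapsto\prod_v(\gamma,1)$. A function $f$ is *genuine* if $f(\zeta g)=\zeta f(g)$ for $\zeta\in\mu_4$.

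For odd $q$, let $T'=T'_v$ be $q^{-2}$ times the sum of the right translations over $Kh(\varpi^2)K/K$. Let $T=T_v$ be $q^{-1/2}$ times the usual Hecke operator of $H(F_v)$. Consider a normalized unramified principal series of $G'_v$ in whose inducing representation $h(a^{-2})$ acts by $\mu(a)$. The eigenvalue of $T'$ on it is $\mu(\varpi)+\mu(\varpi)^{-1}$, which is also the eigenvalue of $T$ on $I(\mu,\mu^{-1})$.

Accordingly, a genuine cuspidal representation $\pi'$ of $G'(\mathbb A)$ *lifts* to a cuspidal representation $\pi$ of $H(\mathbb A)$ if the eigenvalues of $T'_v$ on $\pi'$ and of $T_v$ on $\pi$ agree for almost all $v$. Cuspidal representations are understood to be irreducible subspaces of $L^2$. Let $L_\pi$ be the closed span of all $\pi'$ which lift to $\pi$. On either group put
$$W(\varphi)=\int_{F\backslash\mathbb A}\varphi\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}\right)e(x)\,dx .$$
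We call $\pi'$ *$\psi$-generic* if $W$ is nonzero on its smooth vectors.

Embed $H$ in $\mathrm{SL}(3)$ by $\mathrm{Sym}^2\otimes\det^{-1}$, so that the upper unipotent matrices and the matrices $\mathrm{diag}(t,1)$ become
$$\nu(x)=\begin{pmatrix}1&x&x^2\\0&1&2x\\0&0&1\end{pmatrix},\qquad a(t)=\mathrm{diag}(t,1,t^{-1}).$$
Let $\Theta=\otimes\Theta_v$ be an exceptional automorphic representation of the double cover of $\mathrm{GL}(3,\mathbb A)$ ([KP]), realized in smooth functions $\Phi$. In Lemma 2 we attach to $\psi$ a character $\varepsilon=\prod\varepsilon_v$ of the preimage of $H(\mathbb A)$. It takes the values $\pm1$, is nontrivial on the kernel of the cover, and is trivial on $H(F)$. Twisting by $\varepsilon$ makes $\Theta$ a representation of $H(\mathbb A)$, and $\theta_\Phi=\varepsilon\Phi$ is a function of moderate growth on $H(F)\backslash H(\mathbb A)$. The *period* of a cusp form $\varphi$ is
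$$\langle\theta_\Phi,\varphi\rangle=\int_{H(F)\backslash H(\mathbb A)}\theta_\Phi(h)\overline{\varphi(h)}\,dh .$$

**Theorem 1.** *A cuspidal representation $\pi$ of $H(\mathbb A)$ is the lift of a $\psi$-generic genuine cuspidal representation of $G'(\mathbb A)$ if and only if $\langle\theta_\Phi,\varphi\rangle\ne0$ for some $\Phi\in\Theta$ and some smooth $\varphi\in\pi$.*

To state the identity behind this theorem we need two orbital integrals. For a genuine $f\in C_c^\infty(G'_v)$ and $c\in F_v^\times$ put
$$\delta_f(g)=\int_{F_v}f(n(x)g)e(x)\,dx,\qquad O(c,f)=\int_{F_v}\delta_f(w(c)n(x))e(x)\,dx .$$

Let $N_3$ be the upper unipotent subgroup of $\mathrm{GL}(3)$. The linear form
$$\lambda(\Phi)=\int_{N_3(F)\backslash N_3(\mathbb A)}\Phi(u)\psi(u_{23})\,du$$
is nonzero and factorizes as $\otimes\lambda_v$ (Section 3). The preimage $M_1$ of the upper left copy of $\mathrm{SL}(2)$ is Kubota's double cover. We use the symbols $n,\bar n,h,w$ in $M_1$ too, where (1) and (2) hold with $(\ ,\ )_2$. For $\Phi\in\Theta_v$ and $g\in M_1$ put
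$$\Lambda_\Phi(g)=\lambda_v(g\Phi),\qquad\Omega(c,\Phi)=\int_{F_v}\Lambda_\Phi(w(c)n(x))\,e(cx^2+x)\,dx .$$
We say that $f$ and $\Phi$ *match* if
$$O(16c,f)=e(1/8c)\,\Omega(c,\Phi)\qquad\text{for all }c\in F_v^\times .$$

Call a finite $v$ *good* if $q$ is odd, $\psi_v$ has conductor $R$, and $\Theta_v$ has a spherical vector $\Phi^0$ with $\lambda_v(\Phi^0)=1$. Almost all $v$ are good. At such a place let $f^0$ be the genuine function supported on $\mu_4K$ which equals $1$ on $K$.

For $f=\otimes f_v$ form the compactly supported Poincaré series $P_f(g)=\sum_{N(F)\backslash G(F)}\delta_f(\gamma g)$. Let $P_f^\pi$ be its orthogonal projection to $L_\pi$. Let $\theta_\Phi^\pi$ be the smooth vector of $\pi$ which satisfies $\langle\theta_\Phi^\pi,\varphi\rangle=\langle\theta_\Phi,\varphi\rangle$ for all smooth $\varphi\in\pi$. Its existence is shown in Section 5. Write $r$ for the right regular representation, and put $k^*(g)=\overline{k(g^{-1})}$.

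**Theorem 2.** *Suppose that $f=\otimes f_v$ and $\Phi=\otimes\Phi_v$ match at every $v$. Then for every cuspidal $\pi$ we have*
$$W(P_f^\pi)=W(\theta_\Phi^\pi).$$
*In particular, if $\overline f=k*k^*$ with $k$ smooth and compactly supported, then*
$$\sum_{\varphi'}|W(r(k)\varphi')|^2=\sum_\varphi\langle\theta_\Phi,\varphi\rangle\,W(\varphi).$$
*Here $\varphi'$ ranges over an orthonormal basis of $L_\pi$, and $\varphi$ over an orthonormal basis of $\pi$ adapted to the types of a maximal compact subgroup.*

The next theorem supplies matching pairs.

**Theorem 3.**

(a) *If $v$ is good, then $Q(T')f^0$ and $Q(T)\Phi^0$ match for every polynomial $Q$.*

(b) *If $v$ is finite, of any residual characteristic, then every $f$ matches some $\Phi$, and every $\Phi$ matches some $f$.*

(c) *If $v=\infty$, then every $f$ supported sufficiently near $\mu_4h(-1)$ matches some $\Phi$. Every $\Phi$ for which $\Omega(\cdot,\Phi)$ has compact support in $F_\infty^\times$ matches some $f$.*

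## 2. The image of the lifting

We now deduce Theorem 1 from Theorems 2 and 3. In one direction we detect genericity with test functions concentrated near the identity, as is done for character identities in [FK] and [F2].

*Proof of Theorem 1.* Suppose that $W(\varphi')\ne0$ for a smooth $\varphi'\in L_\pi$. Choose a large finite set $S$ of places. Take $k=\otimes k_v$ with $k_v=\overline{f^0}$ outside $S$, and with $k_v$ an approximate identity for $v\in S$. If the supports are small, then $W(r(k)\varphi')\ne0$. Define $f$ by $\overline f=k*k^*$. Then $W(P_f^\pi)$ is the sum of squares in Theorem 2, by the computation at the end of Section 5. Hence it is positive.

The element $h(-1)$ is central and rational. Translating $f$ by it changes neither $P_f$ nor the components $f^0$. By Theorem 3 the translate matches some $\Phi$. Theorem 2 gives $W(\theta_\Phi^\pi)>0$, so the period is nonzero.

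Conversely, suppose that the period is nonzero. We must choose $\Phi$ so that Theorem 3(c) applies. Let $v_1,\dots,v_s$ be the archimedean places in the usual sense, and let $Z$ be the root subgroup of the $(1,3)$-entry. A Schwartz function $\beta$ on $Z(F_{v_j})=\mathbb C$ acts on $\Theta$ by convolution. This multiplies $\Lambda_\Phi(w(c)n(x))$ by the Fourier transform $\widehat\beta(c_{v_j})$. We claim that there are $\beta_j$, with $\widehat\beta_j\in C_c^\infty(\mathbb C^\times)$, such that all the maps
$$p_j:\Phi\mapsto\theta^\pi_{\beta_1\cdots\beta_j\Phi}$$
are nonzero.

Assume that $p_{j-1}\neq0$, but that $p_{j-1}\circ\beta=0$ for all such $\beta$ at $v_j$. Choose a smooth $\varphi\in\pi$ for which $\ell(\Phi)=\langle p_{j-1}\Phi,\varphi\rangle$ is a nonzero form. The map $p_{j-1}$ commutes with $H(F_{v_j})$. So for each $y\in H(F_{v_j})$ the function $z\mapsto\ell(yzy^{-1}\Phi)$ has Fourier transform supported at $0$, and is a polynomial. Its degree is bounded independently of $\Phi$, since the functions in $\Theta$ have a common order of growth and $\varphi$ decreases rapidly. Hence a power of each $X\in\mathrm{Lie}(yZy^{-1})$ kills $\ell$.

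Let $\mathfrak g=\mathfrak{sl}(3,\mathbb C)$, viewed as a real Lie algebra, and let $L$ be the $\mathfrak g$-module generated by $\ell$. Each such $X$ is ad-nilpotent, so it acts locally nilpotently on $L$. The span of the elements of $\mathfrak g$ which act locally nilpotently on $L$ is therefore stable under $\exp(t\,\mathrm{ad}X)$, and so under $\mathrm{ad}X$. The elements $X$ span the five dimensional $H$-submodule of $\mathfrak{sl}(3,\mathbb C)$, which generates $\mathfrak g$. Thus $\mathfrak g$ has a basis acting locally nilpotently on $L$. By the Poincaré–Birkhoff–Witt theorem, $L$ is finite dimensional.

The vectors of $\Theta$ which are finite under a maximal compact subgroup are dense and $\mathfrak g$-isotypic. So the component of $\Theta$ at $v_j$ is finite dimensional, and $\mathrm{Lie}\,N_3(F_{v_j})$ acts nilpotently on $\Theta$. But it acts on $\lambda\ne0$ through a nonzero character. This contradiction proves the claim.

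Choose then a pure tensor $\Phi$ in the image of $\beta_1\cdots\beta_s$ with $\theta_\Phi^\pi\ne0$. If $B$ is the Borel subgroup of $H$, then $H(F)B(\mathbb A)$ is dense in $H(\mathbb A)$. So the Fourier expansion of the cusp form $\theta_\Phi^\pi$ gives $t\in\mathbb A^\times$ with $W(\theta^\pi_{a(t)\Phi})\ne0$. By (3) below, $\Omega(\cdot,a(t)\Phi_\infty)$ has compact support in $F_\infty^\times$. By Theorem 3, $a(t)\Phi$ matches some $f$, and Theorem 2 gives $W(P_f^\pi)\ne0$. Hence some irreducible summand of $L_\pi$ is $\psi$-generic. $\square$

**Corollary.** *A cuspidal representation $\pi$ of $\mathrm{PGL}(2,\mathbb A)$ is the lift of a genuine cuspidal representation of $G'(\mathbb A)$ if and only if the period is nonzero on $\pi\otimes(\chi\circ\det)$ for some idèle class character $\chi$ with $\chi^2=1$.*

*Proof.* Every cuspidal $\pi'$ is generic for $x\mapsto\psi(mx)$, for some $m\in F^\times$. By Lemma 2 this change of $\psi$ multiplies $\varepsilon$ by $\prod_v(m,\det)_2$. Every $\chi$ with $\chi^2=1$ has the form $\prod_v(m,\cdot)_2$. Now apply Theorem 1. $\square$

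## 3. Review of the theta representation

Let $M_2$ be the preimage of the lower right copy of $\mathrm{SL}(2)$. For $j=1,2$, let $U_j$ be the unipotent radical of the standard maximal parabolic subgroup whose Levi subgroup contains $M_j$. Unipotent subgroups lift uniquely to the cover. Write $h_j(a)$ for the element $h(a)$ of $M_j$. Then $h_1(a)h_2(b)=(a,b)_2\,h_2(b)h_1(a)$. Put $\tau(a,b)=h_1(a^{-2})h_2(b^{-2})$.

For finite $v$ put $\Gamma(c)=\int e(cx^2)\,dx$, the integral being taken over any sufficiently large ball. Let $\omega_b$ be the even Weil representation of $M_j$, on even Schwartz functions $\xi$, in which $n(x)$ acts by $\psi(bxy^2)$. We use the following standard facts about it.

- The $\omega_b$, for $b\in F_v^\times/F_v^{\times2}$, are irreducible and pairwise inequivalent.
- The element $h(a)$ sends $\xi(y)$ to $\Gamma(ab)\Gamma(b)^{-1}\xi(y/a)$, and $w(1)$ acts by a multiple of a Fourier transform.
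- The $N$-invariant forms on $\omega_b$ are the multiples of $\xi\mapsto\xi(0)$. A nonzero form with character $\psi(ax)$, $a\neq0$, exists only if $a/b$ is a square. It is then a multiple of $\xi\mapsto\xi(\sqrt{a/b})$.
- At a good place $\omega_b$ has no spherical vector if $\mathrm{val}(b)$ is odd. If $b$ is a unit, the spherical vectors are the multiples of the characteristic function of $R$.

About $\Theta$ we use the following known results.

**(A)** *The functions $\Phi\in\Theta$ have no nondegenerate Whittaker coefficients, and $\lambda\ne0$. The constant term along $N_3$ satisfies $\Phi_{N_3}(\tau(a,b)g)=|ab|\,\Phi_{N_3}(g)$ for $a,b\in\mathbb A^\times$.*

See [KP], §§I.3 and II.2, [BG], and [C], Theorem 1.1.

**(B)** *Let $v$ be finite. Then $\tau(a,b)$ acts by $|ab|$ on the $N_3$-coinvariants of $\Theta_v$. The module $J_j$ of $U_j$-coinvariants is isomorphic, under $M_j$, to the direct sum of the $\omega_b$ over $b\in F_v^\times/F_v^{\times2}$.*

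Indeed, by [KP], Theorem I.2.9, the $N_3$-coinvariants form an irreducible module of the cover of the torus, with this exponent. Hence $J_j$ is an exceptional representation of the Levi subgroup, and these are described in [GP]. See also [FKS].

We shall often use the following consequence of (B).

**(C)** *A diagonal element of the cover on which the $j$th simple root takes the value $s^2$ acts on each $\omega_b\subset J_j$ by $\xi(y)\mapsto\kappa\,\xi(sy)$, with $\kappa$ a scalar. For the element $\tau(a,a')$ we have $\kappa=|aa'|$.*

To see this, write the element as the product of $h_j(1/s)$ and an element centralizing $M_j$. Apply Schur's lemma, and read off $\kappa$ at $y=0$.

By (B), at a finite place a form with $\lambda_v(u\Phi)=e(u_{23})\lambda_v(\Phi)$ for $u\in N_3$ is unique up to a scalar. Hence $\lambda=\otimes\lambda_v$. We may write $\lambda_v(\Phi)=\xi_\Phi(1)$, where $\xi_\Phi$ is the component of $\Phi$ in $\omega_{-1}\subset J_2$.

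**Lemma 1.** (i) *If $\tilde z$ lies above $\mathrm{diag}(t^2,t^{-1},t^{-1})$, then $\lambda_v\circ\tilde z=\pm|t|^{3/2}\lambda_v$.*

(ii) *For finite $v$ we have $\Lambda_\Phi(h(t^2))=|t|^{-1}\xi_\Phi(t)$.*

(iii) *At a good place, the function $D(a)=\Lambda_{\Phi^0}(h(a))$ equals $|a|^{-1/2}$ if $\mathrm{val}(a)$ is even and nonnegative. It is zero otherwise.*

*Proof.* We have $\tilde z^2=\tau(t^2,t)$ and $h(t^2)=\tau(1/t,1)$. So (C) gives (ii), and gives (i) for finite $v$. The global form $\lambda$ is invariant under the rational elements $\tilde z$. This gives (i) at $\infty$ for $t\in F^\times$, and then for all $t$ by continuity.

For a unit $u$ we have $h(t^2u)=h(t^2)h(u)$, so (ii) gives (iii) when the valuation is even. In general $\lambda_v\circ h(a)$ is a form on $J_2$ with character $e(ax)$. It kills the spherical vector when $\mathrm{val}(a)$ is odd. $\square$

**Lemma 2.** *There is a genuine character $\varepsilon_v$ of the preimage of $H(F_v)$, with values $\pm1$, such that the resulting action of $H(F_v)$ on $\Theta_v$ satisfies*
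$$\Lambda_{a(t)\Phi}(w(c)n(x))=|t|^{3/2}(c,t)_2\,\Lambda_\Phi(w(t^2c)n(x/t)).\tag3$$
*At a good place $H(R)$ fixes $\Phi^0$. The product $\varepsilon=\prod\varepsilon_v$ is trivial on $H(F)$. Replacing $\psi(x)$ by $\psi(mx)$ multiplies $\varepsilon_v$ by $(m,\det)_2$.*

*Proof.* Let $\tilde A$ be the preimage of the group of the $a(t)$. For $\tilde a$ above $a(t)$ define $\tilde z$ by $w(1)\tilde a=\tilde z\,h(t^2)w(1)$. Then $\tilde z$ is as in Lemma 1(i), and $\tilde a\mapsto\tilde z$ is a homomorphism. Let $\varepsilon_v(\tilde a)$ be the sign which occurs there. Since $h(c)\tilde z=(c,t)_2\,\tilde zh(c)$, formula (3) follows from (1).

We have to extend $\varepsilon_v$ from $\tilde A$. At $\infty$ the cover splits and $F_\infty^\times$ is connected, so there is nothing to do. Let $v$ be finite. The group $\tilde A$ lies in the Kubota cover attached to the highest root. By (1) it is abelian, and the Weyl element of that cover acts on it by inversion. The Weyl element of $H$ differs from this one by a diagonal matrix with entries $\pm1$. The lifts of such a matrix centralize $\tilde A$, because $-1$ is a square. So the Weyl element of $H$ also inverts $\tilde A$.

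Let $\bar\nu(x)$ denote the lower unipotent elements of $H$, and form $s(t)=\nu(t)\bar\nu(-1/t)\nu(t)$ in the cover. Then $s(t)=\tilde as(1)\tilde a^{-1}$, whence $s(t)s(1)^{-1}=\tilde a^2$. This is multiplicative in $t$. The other relations in Steinberg's presentation of $\mathrm{SL}(2,F_v)$ ([S], §6) hold because unipotent subgroups lift uniquely. So the lifts of $\nu$ and $\bar\nu$ generate a homomorphic image $H^+$ of $\mathrm{SL}(2,F_v)$. It is an open normal subgroup of the preimage of $H(F_v)$, this preimage equals $H^+\tilde A$, and $H^+\cap\tilde A=\tilde A^2$. Therefore the quadratic character $\varepsilon_v$ extends, trivially on $H^+$.

At a good place $\varepsilon_v$ is trivial on the integral lifts of the $a(u)$, $u\in R^\times$, since $\lambda_v(\Phi^0)\ne0$. Globally $\varepsilon$ is trivial on the rational $a(t)$, since $\lambda$ is invariant under the rational $\tilde z$. Together with unipotent elements, these generate $H(R)$ and $H(F)$ respectively. Finally, the change of $\psi$ replaces $\lambda$ by $\lambda\circ h(m)$, and this multiplies the sign in Lemma 1(i) by $(m,t)_2$. $\square$

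If $g\in M_1$ has bottom row $(c,d)$ and $u\in U_1$, then
$$\Lambda_{u\Phi}(g)=e(cu_{13}+du_{23})\Lambda_\Phi(g).\tag4$$
So for finite $v$ the function $\Lambda_\Phi$ vanishes when $(c,d)$ is large. For $v=\infty$, differentiating (4) shows that $\Lambda_\Phi(w(c)n(x))$ and its derivatives decrease rapidly in $x$, locally uniformly in $c$. In both cases $\Omega(c,\Phi)$ converges and is smooth in $c$.

**Lemma 3.** *Every smooth genuine function of compact support on $N\backslash M_1$ is of the form $\Lambda_\Phi$.*

*Proof.* The space of the $\Lambda_\Phi$ is nonzero and stable under right translation. By (4), convolution with Schwartz functions on $U_1$ shows that it is stable under multiplication by $C_c^\infty(F_v^2)$. Now use a partition of unity. $\square$

**Lemma 4.** *Put $\lambda'(\Phi)=\int_{N_3(F)\backslash N_3(\mathbb A)}\Phi(u)e(u_{12})\,du$. For a pure tensor $\Phi$ we have*
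$$W(\theta_\Phi)=\lambda'(\Phi)+\lambda(h(-1/2)\Phi)+\sum_{c\in F^\times}\prod_v\Omega(c,\Phi_v).$$

*Proof.* Expand $\Phi$ along $U_1$. Expand the coefficient attached to $e(u_{23})$ further along $N$. By (A) only the constant term survives, so this coefficient is $\lambda(g\Phi)$. Hence
$$\Phi(g)=\Phi_{U_1}(g)+\sum_{d\in F^\times}\lambda(h(d)g\Phi)+\sum_{c\in F^\times}\sum_{y\in F}\lambda(w(c)n(y)g\Phi),$$
with absolute and locally uniform convergence. Put $g=\nu(x)$ and integrate against $e(x)$ over $F\backslash\mathbb A$. The first term gives $\lambda'(\Phi)$. The term indexed by $d$ carries the character $e((2d+1)x)$, so only $d=-1/2$ contributes. By (4) the term indexed by $(c,y)$ equals $e(c(x+y)^2)\,\lambda(w(c)n(x+y)\Phi)$. The sum over $y$ therefore unfolds the integral to $\mathbb A$. $\square$

## 4. The unramified case

In this section $v$ is good, and we prove Theorem 3(a). Put $\chi(u)=(u,\varpi)$ for units $u$, and $\eta(d)=(d,\varpi)_2$ for all $d\ne0$. Put
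$$\varsigma=\chi(-1)=(\varpi,\varpi)=\eta(2),\qquad \mathbf g=\sum_z\overline\chi(z)e(z/\varpi).$$
Sums over $z$ run over the nonzero residues modulo $\varpi$. We have $|\mathbf g|^2=q$ and $\sum\chi(z)e(z/\varpi)=\varsigma\overline{\mathbf g}$.

Define polynomials by $C_{-1}=0$, $C_0=1$ and $C_{k+1}=XC_k-C_{k-1}$. Put $Q_0=1$, and $Q_k=C_k-q^{-1}C_{k-2}$ for $k\ge1$. Then $Q_1=X$, $Q_2=X^2-1-q^{-1}$, and $Q_{k+1}=XQ_k-Q_{k-1}$ for $k\ge2$. It suffices to treat $Q=Q_k$.

We begin with $G'$. Consider the genuine right $K$-invariant functions $\delta$ with $\delta(n(x)g)=\psi(x)\delta(g)$. Such a function is determined by the numbers $d_j=\delta(h(\varpi^{-j}))$, which vanish for $j<0$. For $j\geq0$ let $\delta_j$ be the function with $d_j=1$ and all other $d_{j'}=0$. Then $\delta_0=\delta_{f^0}$, and $\delta_j(h(\varpi^{-j}u))=\chi(u)^j$ by (1).

**Lemma 5.** *For $k\ge1$ we have $Q_k(T')\delta_0=q^{-2k}(\delta_{2k}+\mathbf g\,\delta_{2k-1})$.*

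*Proof.* Conjugation by $h(\varpi^2)$ respects the lifts of unipotent elements and fixes the $h(u)$. Hence $Kh(\varpi^2)K$ maps injectively to $G(F_v)$. By (1) it contains $h(\varpi^{-2})$. Its cosets modulo $K$ are represented by

- the element $h(\varpi^2)$;
- the elements $n(x)h(\varpi^{-2})$, with $x\in R/\varpi^4R$;
- suitable $\mu_4$-multiples of the $n(x)h(a)$, where $a=\varpi^{-l}$, $|l|\le1$, $\mathrm{val}(x)=l-2$, and $x$ is taken modulo $\varpi^{2l}R$.

In the last case (1) and (2) give
$$w(1)n(x)h(a)=w(1/a)n(a^2x)=(x,-a)^{-1}n(-1/x)h(ax)\bar n(1/a^2x).$$
Also $h(ax)\in\eta(x)h(\varpi^{-2})K$. So the required multiple is $(x,-a)\eta(x)n(x)h(a)$.

The factor $(x,-a)\eta(x)$ transforms under units by the nontrivial character $\chi^{2-l}$. In $(T'\delta)(h(\varpi^{-j}))$ it is summed against $\psi(\varpi^{2j}x)$, so the sum vanishes unless $l=1-2j$. For $(j,l)=(0,1)$ we get $q^2\sum\chi(z)\psi(z/\varpi)\,d_1=q^2\overline{\mathbf g}d_1$. For $(j,l)=(1,-1)$ we have $h(\varpi^{-1})h(\varpi)=\varsigma$, and we get $\varsigma\sum\overline\chi(z)\psi(z/\varpi)\,d_0=\mathbf gd_0$. The cosets of the first two kinds give $d_{j-2}+q^4d_{j+2}$. Therefore
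$$q^2T'\delta_0=\delta_2+\mathbf g\delta_1,\qquad q^2T'\delta_1=\delta_3+q^2\overline{\mathbf g}\delta_0,\qquad q^2T'\delta_j=\delta_{j+2}+q^4\delta_{j-2}\quad(j\ge2).$$
The lemma now follows from the recursion for the $Q_k$. $\square$

We write $O(c,\delta)$ for $O(c,f)$ when $\delta=\delta_f$. By (2),
$$O(c,\delta)=\delta(h(c))+|c|^{-1}\int_{|d|>|c|}(d,-c)\,\delta(h(d))\,e\Big(\frac{d+d^{-1}}c\Big)\,dd.\tag5$$

We turn to $H$. Let $\ell$ be any form on $\Theta_v$ with $\ell(\nu(x)\Phi)=\psi(x)\ell(\Phi)$. On $H(R)$-fixed vectors put $\ell_k=q^{k/2}\ell\circ a(\varpi^k)$. Then $\ell_{-1}=0$, and $\ell_k\circ T=\ell_{k+1}+\ell_{k-1}$ for $k\ge0$. Hence
$$\ell(C_k(T)\Phi^0)=q^{k/2}\ell(a(\varpi^k)\Phi^0).\tag6$$
This applies to $\Omega(c,\Phi)$, which equals $\int\lambda_v(w(c)\nu(x)\Phi)e(x)\,dx$ by (4).

For $k\ge0$ and $m=\mathrm{val}(c)\ge0$ put
$$E_k(c)=q^m\int_R\eta(d)^mD(d)\,e\Big(\frac{d^2+\varpi^kd}c\Big)\,dd .$$
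Put $E_k(c)=0$ if $m<0$ or $k=-1$.

**Lemma 6.** *We have $\Omega(c,C_k(T)\Phi^0)=q^{-2k}\eta(c)^kE_k(\varpi^{2k}c)$.*

*Proof.* Put $c'=\varpi^{2k}c$ and $m=\mathrm{val}(c')$. By (6) and (3) the left side equals
$$q^{-2k}\eta(c)^k\,q^m\int_{F_v}\Lambda_{\Phi^0}(w(c')n(d/c'))\,e\Big(\frac{d^2+\varpi^kd}{c'}\Big)\,dd .$$
By (1) and (2), the value of $\Lambda_{\Phi^0}$ here is $D(c')$ for $d\in c'R$, and $(d,c')_2D(d)=\eta(d)^mD(d)$ for the other $d$. So it vanishes identically if $m<0$. If $m\ge0$, the exponential is $1$ on $c'R$. By Lemma 1(iii) the mean value of $\eta^mD$ on $c'R$ is $D(c')$. The lemma follows. $\square$

We also need that, for $m=\mathrm{val}(c)\ge2$,
$$\int_{\varpi R}\eta(d)^{m+1}D(d)\,e(d/c)\,dd=0.\tag7$$
For even $m$ only the shell $\mathrm{val}(d)=m-1$ could contribute, and $D$ vanishes on it. For odd $m$ that shell gives $-q^{-(m+1)/2}$. The shells with $\mathrm{val}(d)\ge m$ together give $q^{-(m+1)/2}$, and the others give $0$.

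**Proposition 1.** *For $k\ge1$, the elements $Q_k(T')f^0$ and $Q_k(T)\Phi^0$ match.*

*Proof.* Write $c'=\varpi^{2k}c=\varpi^mu$, with $u$ a unit. We show that both $O(c,Q_k(T')f^0)$ and $\Omega(c,Q_k(T)\Phi^0)$ equal $q^{-2k}\eta(u)^k$ times
$$1\ \ (m=0),\qquad\sum_z\eta(z)e(z^2/c')\ \ (m=1),\qquad q\ \ (m=2),\qquad0\ \ (\text{all other }m).\tag8$$
This suffices. Indeed, the common value is unchanged by $c\mapsto16c$, and $e(1/8c)=1$ wherever it is nonzero.

Let $j\ge1$ and $c=\varpi^{l-j}u$. By (5), $O(c,\delta_j)$ is $0$ for $l<0$ and $\chi(u)^j$ for $l=0$. For $l\ge1$ it is
$$\varsigma^{jl}\chi(u)^jq^l\int_{R^\times}\chi(z)^l\,e\Big(\frac{z+\varpi^{2j}/z}{u\varpi^l}\Big)\,dz .$$
The phase has no critical point, so this vanishes for $l\ge2$. For $l=1$ it equals $\varsigma^{j+1}\chi(u)^{j+1}\overline{\mathbf g}$. Lemma 5 now gives (8) for $m\ne1$. For $m=1$ it gives
$$\chi(u)\varsigma\overline{\mathbf g}+\overline\chi(u)\mathbf g=\sum_z(\chi+\overline\chi)(z)\,e(z/c')=\sum_z\eta(z)e(z^2/c'),$$
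since $\chi+\overline\chi=\chi\cdot(1+\eta)$.

On the other side, by Lemma 6 we must show that $E_k(c')-q^3E_{k-2}(c'/\varpi^4)$ is given by (8). Split $E_k(c')$ into the integrals over $R^\times$ and over $\varpi^2R$. The first is $1-q^{-1}$ for $m=0$, the sum in (8) for $m=1$, and $0$ for $m\ge2$.

If $0\le m\le3$, the exponential is trivial on $\varpi^2R$. The second integral is then $q^{m-1}$ for even $m$ and $0$ for odd $m$, while $E_{k-2}(c'/\varpi^4)=0$. This proves (8) for $m\le3$.

Let $m\ge4$. If $k\ge2$, the substitution $d\mapsto\varpi^2d$ turns the second integral into $q^3E_{k-2}(c'/\varpi^4)$. If $k=1$, take $d(1+d/\varpi)$ as a new variable on $\varpi^2R$. This preserves the measure, $\eta$ and $D$. The integral then vanishes by (7), applied to $c'/\varpi$. $\square$

**Proposition 2.** *The elements $f^0$ and $\Phi^0$ match.*

*Proof.* We must show that $O(16c,\delta_0)=e(1/8c)E_0(c)$. Put $m=\mathrm{val}(c)$. Both sides are $0$ for $m<0$ and $1$ for $m=0$. For $m\ge1$, (5) gives
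$$O(16c,\delta_0)=q^m\int_{R^\times}\chi(z)^m\,e\Big(\frac{z+z^{-1}}{16c}\Big)\,dz .$$

For $m=1$ the assertion is the identity of Herman [H], and we include a short proof. Let $\phi$ be any function on the residue field, and put $\eta(0)=0$. If $y=s+s^{-1}$, then $y\pm2=(s\pm1)^2/s$. So the sum of $\eta(s)$ over the solutions $s$ is $\eta(y+2)+\eta(y-2)$. Using the symmetries $z\mapsto z^{-1}$ and $y\mapsto-y$, we get
$$\sum_z\chi(z)\phi(z+z^{-1})=\tfrac12\sum_{s\neq0}\eta(s)\phi(s^2+s^{-2})=\sum_y\eta(y-2)\phi(y^2-2).$$
Take $\phi(t)=e(t/16c)$ and $y=4d+2$. The right side becomes $e(1/8c)\sum_d\eta(d)e((d^2+d)/c)$, which is $e(1/8c)E_0(c)$.

Let $m\ge2$. Then $\Gamma(c)=q^m\int_{\varpi R}e(y^2/c)\,dy$. Only the classes $z\equiv\pm1$ modulo $\varpi$ contribute to $O$. On them $z+z^{-1}=\pm2+y^2$, where $y=(z\mp1)/\sqrt z$. Hence
$$O(16c,\delta_0)=e(1/8c)\,\Gamma(c)\,\big(1+\varsigma^me(-1/4c)\big).$$

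In $E_0(c)$ the units contribute only through the class $d\equiv-1/2$. This gives $\varsigma^me(-1/4c)\Gamma(c)$. On $\varpi R$ take $d+d^2$ as a new variable. By (7) the contribution of $\varpi R$ is
$$q^m\int_{\varpi R}\eta(d)^mD(d)e(d/c)\,dd=q^m\int_{\varpi R}(1+\eta(d))D(d)e(d/c)\,dd .$$
The measure $(1+\eta(d))D(d)\,dd$ is the image of $dy$ under $y\mapsto y^2$. So this contribution is $\Gamma(c)$. The proposition follows, and with it Theorem 3(a). $\square$

## 5. The global comparison

We now prove Theorem 2. Let $S\ni\infty$ be a finite set of places. Assume that at each $v\notin S$ the place is good, $\pi_v$ is unramified, $f_v=f^0$ and $\Phi_v=\Phi^0$. Let $\alpha=(\alpha_v)_{v\notin S}$ be the eigenvalues of the $T_v$ on $\pi$. For a polynomial $Q$ in variables indexed by the $v\notin S$, put
$$\Delta(Q)=W(Q(T')P_f)-W(Q(T)\theta_\Phi).$$
Let $\mu_{\rm Pl}$ be the product over $v\notin S$ of the spherical Plancherel measures of the groups $H(F_v)$. Each factor is a probability measure on $[-2,2]$ without atoms. Each $Q_k$ with $k\ge1$ has integral zero against it, since $Q_k(T)$ is supported on a nontrivial double coset.

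**Proposition 3.** *We have $\Delta(Q)=\Delta(1)\int Q\,d\mu_{\rm Pl}$.*

*Proof.* It suffices to show that $\Delta(Q)=0$ for $Q=\prod_vQ_{k_v}$ when $k_v\ge1$ for some $v$. The Bruhat decomposition gives
$$W(P_f)=\delta_f(1)+\delta_f(h(-1))+\sum_{c\in F^\times}\prod_vO(16c,f_v).$$
Apply this to $Q(T')f$, and apply Lemma 4 to $Q(T)\Phi$. The two sums over $c$ agree by Theorem 3(a), because $e(1/8c)=1$ for $c\in F^\times$. It remains to see that the other four terms vanish. On $G'$ this follows from Lemma 5.

On $H$, regard either of the two terms as a form $\ell$ in the component at $v$. It satisfies the hypothesis of (6), and it factors through $J_1$ or $J_2$. For odd $k$, the form $\ell\circ a(\varpi^k)$ has a character $\psi(bx)$ with $\mathrm{val}(b)$ odd, so it kills $\Phi^0$. For even $k$, note that $a(t^2)$ acts as $\tau(t,t)$. So (C) gives $\ell(a(\varpi^k)\Phi^0)=q^{-k}\ell(\Phi^0)$. Thus $\ell(C_k(T)\Phi^0)$ is $q^{-k/2}\ell(\Phi^0)$ for even $k$ and $0$ for odd $k$. It follows that $\ell(Q_k(T)\Phi^0)=0$ for all $k\ge1$. $\square$

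The function $\theta_\Phi$ need not be square integrable. Fix a place $v_0\notin S$, with residue field of order $q$, and put $Q_*=X_{v_0}^2-(q+2+q^{-1})$. Then $Q_*(\alpha)\ne0$, since $\pi_{v_0}$ is not one dimensional.

**Lemma 7.** *The function $Q_*(T)\theta_\Phi$ and all its derivatives are rapidly decreasing.*

*Proof.* Both simple roots of $\mathrm{GL}(3)$ take the value $t$ on $a(t)$. Hence $\Phi-\Phi_{N_3}$ decreases rapidly on a Siegel set of $H$ ([MW], I.2.10–I.2.12). The function $\varepsilon\Phi_{N_3}$ on $H(\mathbb A)$ is left invariant under $\nu(\mathbb A)$. On spherical functions with this property, $T_{v_0}=q^{1/2}L+q^{-1/2}L^{-1}$, where $L$ is left translation by $a(\varpi)$. By (A), $L^2$ acts on our function by $q^{-2}$. So $Q_*(T)$ kills it. The derivatives are functions of the same form. $\square$

In particular $\theta_\Phi^\pi$ exists. It is $Q_*(\alpha)^{-1}$ times the projection of $Q_*(T)\theta_\Phi$ to $\pi$.

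*Proof of Theorem 2.* On either group, the Hecke operators at the $v\notin S$ act on the vectors of $L^2$ which are spherical outside $S$. They are bounded, selfadjoint, and commute with each other. Let $\mathcal E$ be their joint spectral measure, on a product $\mathcal X$ of compact intervals. The projections $\mathcal E(Y)$ commute with the groups at the places in $S$.

Let $\xi$ be a smooth vector of $L^2$ which is spherical outside $S$. Since $F\backslash\mathbb A$ is compact, $W$ is bounded by a Sobolev norm on vectors of a given level. Hence $\mu_\xi(Y)=W(\mathcal E(Y)\xi)$ is a complex Borel measure on $\mathcal X$. The integral of $Q$ against it is $W(Q(T')\xi)$ or $W(Q(T)\xi)$. Apply Proposition 3 to the polynomials $QQ_*$. By the Stone–Weierstrass theorem we obtain an equality of measures
$$Q_*\cdot\mu_{P_f}-\mu_{Q_*(T)\theta_\Phi}=\Delta(1)\,Q_*\cdot\mu_{\rm Pl}.\tag9$$

We compare the masses at the point $\alpha$. The right side of (9) has none. On the left we must identify the range of $\mathcal E(\{\alpha\})$, which is the joint eigenspace.

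We use the spectral decomposition of [MW], which applies to covers. On the continuous and residual spectra of either group the eigenvalues have the form $\mu(\varpi)+\mu(\varpi)^{-1}$, where $\mu$ is a quasicharacter of $\mathbb A^\times/F^\times$. By [JS], the system $\alpha$ is not of this form. So both eigenspaces are cuspidal. On $H$ the eigenspace lies in $\pi$, by strong multiplicity one. The mass of $\mu_{Q_*(T)\theta_\Phi}$ at $\alpha$ is therefore $Q_*(\alpha)W(\theta_\Phi^\pi)$. Now (9) gives
$$W(P_{f,S})=W(\theta_\Phi^\pi).$$
Here $P_{f,S}$ is the sum of the components of $P_f$ in the cuspidal $\pi'$ which have eigenvalue $\alpha_v$ at every $v\notin S$. As $S$ increases, $P_{f,S}$ tends to $P_f^\pi$ in every Sobolev norm. This proves the first assertion.

For the second assertion, unfolding gives $\langle\varphi',P_f\rangle=W(r(\overline f)\varphi')$ for all $\varphi'$ in $L^2$. If $\overline f=k*k^*$, it follows that $P_f=r(k)P_{\overline k}$. Hence
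$$W(P_f^\pi)=W(r(k)P^\pi_{\overline k})=\|P^\pi_{\overline k}\|^2=\sum_{\varphi'}|W(r(k)\varphi')|^2 .$$
This computation does not use matching. The right side of the formula in Theorem 2 is the expansion of $W(\theta_\Phi^\pi)$ in the chosen basis. $\square$

## 6. Germs of orbital integrals

It remains to prove parts (b) and (c) of Theorem 3. Every function in $C_c^\infty(F_v^\times)$ is of the form $O(\cdot,f)$, with $f$ supported on the big cell. By Lemma 3 it is also of the form $\Omega(\cdot,\Phi)$. This already gives the second half of (c).

By (2), for any $v$,
$$O(c,f)=|c|^{-1}\int(d,-c)\,\delta_f(h(d)\bar n(c/d))\,e\Big(\frac{d+d^{-1}}c\Big)\,dd,\tag{10}$$
$$\Omega(c,\Phi)=|c|^{-1}\int(d,c)_2\,\Lambda_\Phi(h(d)\bar n(c/d))\,e\Big(\frac{d^2+d}c\Big)\,dd.\tag{11}$$

Let $v=\infty$, and let $f$ be supported near $\mu_4h(-1)$. The symbols are trivial, and $d$ stays near $-1$ in (10). Define $d'$ by $4d'+2=(d+1)/\sqrt d$, using a branch of the square root near $-1$. This is a diffeomorphism onto a neighborhood of $-1/2$, and
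$$\frac{d+d^{-1}}{16}=d'^2+d'+\frac18 .$$
Consider $|16|^{-1}\delta_f(h(d)\bar n(16c/d))$, multiplied by the Jacobian of $d$ with respect to $d'$. This is a smooth compactly supported function of the bottom row $(c,d')$. By Lemma 3 it is some $\Lambda_\Phi$. By (10) and (11), $f$ and $\Phi$ match. This proves (c).

Now let $v$ be finite. Both orbital integrals are locally constant and vanish for large $|c|$. So (b) follows from the next proposition, which shows that the two spaces of germs at $c=0$ coincide.

**Proposition 4.** *For sufficiently small $c$, each of the functions $e(-1/8c)\,O(16c,f)$ and $\Omega(c,\Phi)$ has the form*
$$\Gamma(c)\big(A+B\,(2,c)_2\,e(-1/4c)\big)$$
*with constants $A$ and $B$. On each side every pair $(A,B)\in\mathbb C^2$ occurs.*

*Proof.* For small $c$, the variable $d$ in (10) stays in a compact subset of $F_v^\times$, and $\bar n(c/d)$ may be dropped. The amplitude then ranges over a finite set of locally constant functions. So only small neighborhoods of the critical points $d=\pm1$ contribute. There we substitute $y=(d\mp1)/\sqrt d$. Since $\Gamma(16c)=|4|^{-1}\Gamma(c)$ and $(-1,-16c)=(2,c)_2$, we obtain the asserted form with
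$$A=|4|^{-1}\delta_f(1),\qquad B=|4|^{-1}\delta_f(h(-1)).$$
These two numbers are arbitrary.

Fix a small $\epsilon>0$. In the same way, the region $|d|>\epsilon$ of (11) contributes only through $d=-1/2$. It gives the second term, with $B=\Lambda_\Phi(h(-1/2))$.

For the region $|d|\le\epsilon$ we need the behavior of $\Lambda_\Phi$ at small bottom rows. By (4), if $\Phi$ has image zero in $J_1$, then $\Lambda_\Phi$ vanishes at small bottom rows. The element
$$y_0=\tau(\varpi,\varpi^2)=\tau(\varpi^4,\varpi^2)h(\varpi^6)$$
centralizes $M_1$. By (C) it acts on $J_1$ by $q^{-3}$, and $\tau(\varpi^4,\varpi^2)$ acts on $\lambda_v$ by $q^{-6}$. Apply the preceding remark to $y_0\Phi-q^{-3}\Phi$. It gives $\Lambda_\Phi(h(\varpi^6)g)=q^3\Lambda_\Phi(g)$ at small bottom rows. Hence
$$\Lambda_\Phi^\natural(g)=\lim_{j\to\infty}q^{-3j}\Lambda_\Phi(h(\varpi^{6j})g)$$
exists, agrees with $\Lambda_\Phi$ at small bottom rows, and depends only on the image $(\xi_b)_b$ of $\Phi$ in $J_1$.

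The form $\Phi\mapsto\Lambda_\Phi^\natural(1)$ is $N$-invariant, so it is a linear combination of the $\xi_b(0)$. By the formulas for the Weil representation, there are constants $\kappa_b$, independent of $\Phi$, with
$$\Lambda_\Phi^\natural(w(c)n(x))=\sum_b\kappa_b\,\Gamma(bc)\,F_b(x),\qquad F_b(x)=\int\xi_b(y)\psi(bxy^2)\,dy .$$

Take $\epsilon<1$ so small that $\Lambda_\Phi=\Lambda_\Phi^\natural$ on rows of norm at most $\epsilon$, and that $F_b((1+d)x)=F_b(x)$ for $|d|\le\epsilon$. The map $x\mapsto x+cx^2$ is a measure preserving bijection of the ball $|cx|\le\epsilon$, and it leaves each $F_b$ unchanged. So the region $|d|\le\epsilon$ contributes
$$\sum_b\kappa_b\,\Gamma(bc)\int_{|cx|\le\epsilon}F_b(x)e(x)\,dx .$$
For small $c$, Fourier inversion shows that the integral equals $\sum_{by^2=1}|2by|^{-1}\xi_b(y)$. Only the class $b=1$ survives. We obtain the first term, with $A=2|2|^{-1}\kappa_1\xi_1(1)$.

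It remains to see that $\kappa_1\ne0$. By Lemma 1(ii), the functions $\Lambda^\natural_\Phi$ do not all vanish, so some $\kappa_b$ is nonzero. The kernel of $\Phi\mapsto\Lambda_\Phi^\natural$ in $J_1$ is the sum of the $\omega_b$ with $\kappa_b=0$. By (3) this kernel is stable under the $a(t)$, and these permute the $\omega_b$ transitively. Hence all the $\kappa_b$ are nonzero, and $A$ can be prescribed. Finally, by Lemma 3 we can change $B$ arbitrarily without changing $A$. $\square$

This completes the proof of Theorem 3, and so of Theorem 1 and its Corollary.
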